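\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{dfn}[thm]{Definition}
\newcommand{\He}{\mathcal{H}}
\newcommand{\Ch}{\mathcal{C}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hom}{\operatorname{Hom}}

\begin{document}
\title[Representations of lattices in affine buildings]{On the Iwahori-spherical representations of lattices in affine buildings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A unitary module $V$ of the Hecke algebra of an irreducible affine building, subject to a natural positivity condition, determines a unitary representation $\pi_V$ of every cocompact lattice $\Gamma$ of the building. We prove that the irreducible modules outside the discrete series give irreducible, mutually inequivalent representations of $\Gamma$. This extends the theorem of Cowling and Steger to exotic buildings, and it implies that the boundary representation of $\Gamma$ is irreducible. When $V$ is tempered we also characterize $\pi_V$: it is the only irreducible tempered representation of $\Gamma$ whose space of equivariant functions on the chambers contains $V$.
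\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
The subject of this paper is a family of unitary representations of a discrete group $\Gamma$ acting properly and cocompactly on a thick, locally finite, irreducible affine building $\Delta$. Let $\Ch$ be the set of chambers and $\delta$ the Weyl distance. If $\sigma$ is a unitary representation of $\Gamma$, the affine Hecke algebra $\He$ of $\Delta$ acts on the space $L(\sigma)$ of equivariant functions on $\Ch$ with values in $\sigma$. In the other direction, a suitable $\He$-module $V$, for instance a tempered one, determines a unitary representation $\pi_V$ of $\Gamma$. We want to know when $\pi_V$ is irreducible, and for which $\sigma$ the module $V$ occurs in $L(\sigma)$.

For lattices in semisimple groups the first question is answered by the theorem of Cowling and Steger \cite{CS}: an irreducible unitary representation of a simple group remains irreducible on a lattice unless it is square integrable. We prove that the same answer holds for the representations $\pi_V$ on every building $\Delta$ (Theorem \ref{thm:CS}).

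We answer the second question for tempered $\sigma$ (Main Theorem \ref{thm:main}). If $F,F'\in L(\sigma)$ lie in irreducible submodules outside the discrete series, then
\begin{equation}\label{eq:gram}
\bigl(F(c),F'(c')\bigr)=q(w)^{-1}(T_wF,F'),\qquad w=\delta(c',c).
\end{equation}
A priori the left hand side is only invariant under $\Gamma$. Formula (\ref{eq:gram}) says that it depends on nothing but the Weyl distance. It follows that the multiplicity of such a module $V$ in $L(\sigma)$ equals the multiplicity of $\pi_V$ in $\sigma$.

\subsubsection{Motivation}
In dimension two there are buildings with cocompact lattices that do not come from algebraic groups, see for instance \cite{Ra}. Their spherical harmonic analysis is the same as for $p$-adic groups \cite{Pa}. But the argument of \cite{CS} takes place in $L^2(\Gamma\backslash G)$, and here there is no ambient group $G$. Spherical representations were studied for free groups in \cite{FP}, and for a family of groups of type $\tilde A_2$ in \cite{CM}. To our knowledge the irreducibility problem for general lattices in exotic buildings has remained open, even for the representation on the $L^2$-space of the boundary. The boundary is a Poisson boundary of $\Gamma$ (see \cite{De}), so this is a case of the conjecture of Bader and Muchnik \cite{BM} on the irreducibility of boundary representations. We settle this case in Corollary \ref{cor:bdry}.

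The second question goes back to Kuhn and Steger \cite{KS1}, who characterized the spherical series of a free group among its tempered representations by the existence of an eigenvector for the radial operator. Further results and conjectures for free groups are in \cite{Pas}, \cite{KS2}. We know of no previous result of this kind in higher rank, even for spherical representations and lattices in $\operatorname{PGL}_3(\mathbb{Q}_p)$. Our theorem covers all the tempered series, including those induced from discrete series of Levi subalgebras.

\subsubsection{Outline}
The proof proceeds in the following stages.

(1). In Section \ref{sec:pre} we define $L(\sigma)$ and $\pi_V$. We also recall from \cite{Op} Casselman's criteria for $\He$ and the polynomial bound for the operator norms of its standard basis.

(2). In Section \ref{sec:mix} we prove that the affine Weyl group acts with exponential decay of correlations on the space of marked apartments modulo $\Gamma$. It is essential that singular directions are included.

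(3). In Section \ref{sec:irr} we deduce the irreducibility theorem.

(4). In Section \ref{sec:loc} we localize $L(\sigma)$ over the chambers at infinity. This makes Bernstein's elements $\theta_\lambda$ triangular, with contractions on the diagonal. A tempered module outside the discrete series has an eigenvalue of modulus one. By positivity, the extreme component of a corresponding eigenvector is constant along certain horospheres. Together with (2) this leads to (\ref{eq:gram}).

(5). Appendix \ref{app} contains the geometric fact on which both (2) and (4) depend.

\subsubsection{Mautner's argument without root groups}
For a $p$-adic group, an eigenvector of a split element is fixed by the root groups which that element expands or contracts, and commutators produce further root groups. Our substitute for a root group is the operation of changing an apartment on one side of a wall. The commutator relations are replaced by a lemma on generalized polygons, close in spirit to the proof that groups of projectivities are doubly transitive \cite{Kn}.

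Several ideas are taken from earlier work. Bader, Caprace and Lecureux \cite{BCL} used measures on spaces of embedded flats, together with projectivities, to prove ergodicity of the singular Cartan flow in type $\tilde A_2$. The passage from decay of correlations to irreducibility follows the strategy of \cite{CS}, with the norm estimate of \cite{CHH}. The triangularity in (4) is a familiar property of folded galleries, cf.\ \cite{GL}. The realization of tempered representations on a boundary is a basic tool in the work of Kuhn and Steger on free groups.

\section{Preliminaries and description of results}\label{sec:pre}
Our reference for buildings is \cite{AB}. Inner products are linear in the first variable.

\subsection{The affine Weyl group and the building}
Let $\mathfrak{t}$ be a Euclidean space and $\Phi\subset\mathfrak{t}^*$ a reduced irreducible root system, with positive roots $\Phi^+$ and Weyl group $W_0$. Let $X$ be the coroot lattice and $X^+$ its dominant part. The group $W=X\rtimes W_0$ is a Coxeter group with generators $S$ and length function $l$. We write $t_\lambda$ for the translation by $\lambda$ and $\bar w\in W_0$ for the linear part of $w$. We identify $w$ with the image under $w$ of the fundamental alcove, which lies in the dominant cone.

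The walls are the hyperplanes $\{\alpha=k\}$ with $\alpha\in\Phi^+$ and $k\in\Z$, and $\{\alpha>k\}$ is the \emph{positive} side. A subset of $W$ is \emph{convex} if it is an intersection of half-spaces bounded by walls.

Let $\Delta$ be a building of type $(W,S)$, with its complete system of apartments. We assume that each panel of type $s$ has $q_s+1$ chambers, where $2\le q_s<\infty$. The labels $q_s$ extend to a $W$-invariant labeling of the walls. The number $q(w)$ of chambers at Weyl distance $w$ from a given chamber is the product of the labels of the walls separating $1$ and $w$. Both $l(t_\lambda)$ and $q(t_\lambda)$ are $W_0$-invariant in $\lambda$, and $l(t_\lambda)$ is additive on $X^+$. We use three standard facts.
\begin{enumerate}
\item[(B1)] Suppose that $l(ww')=l(w)+l(w')$. Then $\delta(c,c'')=ww'$ if and only if there is a chamber $c'$ with $\delta(c,c')=w$ and $\delta(c',c'')=w'$. This chamber is unique.
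\item[(B2)] If $l(\delta(d,d'))\le R$ then $\delta(c,d')=\delta(c,d)v$ with $l(v)\le R$.
\item[(B3)] A map $a$ from a subset of $W$ to $\Ch$ is an \emph{isometry} if $\delta(a(u),a(v))=u^{-1}v$. Every isometry extends to $W$. The extension is unique on the convex hull of the subset.
\end{enumerate}

Throughout, $\Gamma$ is a discrete group acting on $\Delta$ by type preserving automorphisms, with finite stabilizers $\Gamma_c$ and finitely many orbits on $\Ch$. Let $m$ be the probability measure on $\Gamma\backslash\Ch$ with $m(c)$ proportional to $|\Gamma_c|^{-1}$.

A function $x$ on $\Ch\times\Ch$ has \emph{range} at most $R$ if $x(c,d)=0$ whenever $l(\delta(c,d))>R$. If $x$ is $\Gamma$-invariant and of finite range, then
\begin{equation}\label{eq:mass}
\sum_{c\in\Gamma\backslash\Ch}m(c)\sum_{d\in\Ch}x(c,d)=\sum_{d\in\Gamma\backslash\Ch}m(d)\sum_{c\in\Ch}x(c,d).
\end{equation}
Indeed, on both sides the orbit of $(c,d)$ receives the same multiple of $|\Gamma_c\cap\Gamma_d|^{-1}$.

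\subsection{The Hecke algebra and its complement}
Let $\M$ be the $*$-algebra of $\Gamma$-invariant matrices $x(c,d)$ of finite range. By (\ref{eq:mass}), $\tau(x)=\sum m(c)x(c,c)$ is a trace on $\M$. We put $(x,y)=\tau(y^*x)$.

Let $T_w\in\M$ be the characteristic function of $\{\delta(c,d)=w\}$. The $T_w$ span the affine Hecke algebra $\He$ with labels $q_s$, and the elements $N_w=q(w)^{-1/2}T_w$ are orthonormal. We have an orthogonal decomposition into $*$-invariant $\He$-bimodules
\begin{equation}
\M=\He\oplus\Nc .
\end{equation}
The projection onto $\He$ is $E(x)=\sum_w(x,N_w)N_w$.

Let $\Vert h\Vert_o$ be the norm of $h\in\He$ in the regular representation of $\He$. The trace $\tau$ is faithful on the commutant of $\Gamma$ in $\ell^2(\Ch)$. Hence $\Vert h\Vert_o$ is also the norm of $h$ on $\ell^2(\Ch)$, both being equal to $\lim\tau((h^*h)^n)^{1/2n}$.

\subsection{Casselman's criteria and growth}
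By a \emph{module} we mean a $*$-representation of $\He$ on a Hilbert space. Irreducible modules are finite dimensional. An irreducible module is \emph{tempered} if the norms of the $N_w$ on it grow at most polynomially in $l(w)$. It belongs to the \emph{discrete series} if it occurs in the regular representation. For $\lambda\in X^+$ we put $\theta_\lambda=N_{t_\lambda}$.

\begin{thm}[{\cite[Subsections 2.7 and 6.2]{Op}}]\label{thm:op}
\
\begin{enumerate}
\item[(i)] An irreducible module is tempered if and only if all eigenvalues of all $\theta_\lambda$, $\lambda\in X^+$, have modulus at most $1$. It belongs to the discrete series if and only if they have modulus less than $1$ for all $\lambda\neq0$.
\item[(ii)] $\Vert N_w\Vert_o$ is bounded by a polynomial in $l(w)$.
\end{enumerate}
\end{thm}

The \emph{growth} $r(U)$ of a module $U$ is the infimum of the $\beta\ge0$ such that $\Vert N_w\Vert_U=O(e^{\beta l(w)})$. It is finite, since $\Vert N_s\Vert_U\le q_s^{1/2}$. By (i), an irreducible module is tempered if and only if its growth is $0$.

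\begin{lem}\label{lem:growth}
Let $U$ be a module with a cyclic vector $\xi$ such that $(N_w\xi,\xi)=O(e^{\beta l(w)})$.
\begin{enumerate}
\item[(i)] If $\beta\ge0$ then $\Vert h\Vert_U\le e^{\beta R}\Vert h\Vert_o$ for all $h\in\He$ of range at most $R$. In particular $r(U)\le\beta$.
\item[(ii)] If $\beta<0$ then every irreducible submodule of $U$ belongs to the discrete series.
\end{enumerate}
\end{lem}
\begin{proof}
(i). Fix $h_1\in\He$. The element $h_1^*(h^*h)^nh_1$ has range $2nR+O(1)$, and its coefficients in the basis $N_w$ are $O(\Vert h\Vert_o^{2n})$. Since $W$ has polynomial growth, $((h^*h)^nh_1\xi,h_1\xi)$ is bounded by a polynomial in $n$ times $(e^{\beta R}\Vert h\Vert_o)^{2n}$. This bounds the support of the spectral measure of $h^*h$ at a dense set of vectors, and gives the estimate. The last assertion follows from Theorem \ref{thm:op}(ii).

(ii). The coefficients $(N_w\xi,\xi)$ are square summable. So $h\mapsto(h\xi,\xi)$ extends to a normal positive functional on the von Neumann algebra of the regular representation, and $U$ is a normal representation of that algebra. An irreducible normal representation occurs in the regular representation.
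\end{proof}

\subsection{Equivariant functions and the representations $\pi_V$}
Let $(\sigma,\K)$ be a unitary representation of $\Gamma$. We write $L(\sigma)$, or $L(\K)$, for the Hilbert space of functions $F:\Ch\to\K$ such that $F(\gamma c)=\sigma(\gamma)F(c)$, with
\[
(F,F')=\sum_{c\in\Gamma\backslash\Ch}m(c)\,(F(c),F'(c)).
\]
The formula $(xF)(c)=\sum_dx(c,d)F(d)$ defines a $*$-representation of $\M$ on $L(\sigma)$.

We call $\sigma$ \emph{tempered} if it is weakly contained in the regular representation of $\Gamma$. After a choice of orbit representatives, $x$ acts on $L(\sigma)$ through a finite matrix over $\C[\Gamma]$. For the regular representation we have $L(\sigma)\simeq\ell^2(\Ch)$. Therefore
\begin{equation}\label{eq:temp}
r(L(\sigma))=0\quad\text{if $\sigma$ is tempered.}
\end{equation}

\begin{dfn}
A function $\eta\in L(\sigma)$ is called radial if $(\eta(c),\eta(c'))$ depends only on $\delta(c',c)$. For any $\eta\in L(\sigma)$ we denote by $\K(\eta)$ the closed span of its values.
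\end{dfn}
Clearly $\eta$ is radial if and only if $(x\eta,\eta)=0$ for all $x\in\Nc$. In that case $(xF,F')=0$ for all $x\in\Nc$ and all $F,F'\in\overline{\He\eta}$, because $\Nc$ is a bimodule. Thus (\ref{eq:gram}) holds for such $F$ and $F'$.

The space $\C[\Ch]$ of finitely supported row vectors, with basis $(e_c)$, is a right $\He$-module. Define an $\He$-valued Hermitian form on it by
\[
\tau(\langle f',f\rangle h)=(fh,f')_{\ell^2(\Ch)}\qquad(h\in\He).
\]
Explicitly, $\langle e_{c'},e_c\rangle=q(w)^{-1}T_w$ with $w=\delta(c',c)$. For an irreducible module $V$ we equip $\C[\Ch]\otimes_\He V$ with the form
\begin{equation}\label{eq:form}
(f\otimes v,f'\otimes v')=(\langle f',f\rangle v,v').
\end{equation}

\begin{dfn}
We call $V$ positive if (\ref{eq:form}) is positive semidefinite. In that case $\pi_V$ denotes the unitary representation of $\Gamma$ on the separated completion of $\C[\Ch]\otimes_\He V$.
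\end{dfn}
For $v\in V$ put $F_v(c)=e_c\otimes v$. The map $v\mapsto F_v$ embeds $V$ in $L(\pi_V)$. If $v\ne0$, then $F_v$ is radial and its values span a dense subspace. Hence composition with the $F_v$ gives an injection
\begin{equation}\label{eq:frob}
\Hom_\Gamma(\pi_V,\sigma)\hookrightarrow\Hom_\He(V,L(\sigma)).
\end{equation}

\begin{lem}\label{lem:pos}
If $V$ is tempered, then $V$ is positive and $\pi_V$ is tempered. If $V$ belongs to the discrete series, then $\pi_V$ is a subrepresentation of $\ell^2(\Ch)$.
\end{lem}
\begin{proof}
By Lemma \ref{lem:growth}(i) we have $\Vert h\Vert_V\le\Vert h\Vert_o$ for all $h$. So the state of a unit vector $v\in V$ is a pointwise limit of convex combinations of states $h\mapsto\tau(h_1^*hh_1)$. For $f\in\C[\Ch]$, the function $\gamma\mapsto(\gamma f\otimes v,f\otimes v)$ is then a pointwise limit of convex combinations of the functions $\gamma\mapsto(\gamma fh_1,fh_1)$. Every element of $\C[\Ch]\otimes_\He V$ has the form $f\otimes v$, and the first assertion follows.

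For the second, note that the same construction applied to the regular representation of $\He$ gives $\ell^2(\Ch)$.
\end{proof}

\subsection{Marked apartments and chambers at infinity}\label{sub:inf}
Let $\G$ be the set of isometries $a:W\to\Ch$. For $\alpha\in\Phi$ we say that $a,a'\in\G$ differ by an \emph{$\alpha$-move} if they agree on some half-space $\{\alpha>k\}$. From (B1) and (B3) we obtain:
\begin{enumerate}
\item[(B4)] Let $D\subset W$ be contained in a half-space, let $u\in D$, and suppose that $us$ lies outside the half-space. An isometry $a$ on $D$ extends to $D\cup\{us\}$ in exactly $q_s$ ways: $a(us)$ may be any chamber at Weyl distance $s$ from $a(u)$.
\end{enumerate}

Let $\Omega$ be the set of chambers of the spherical building $\Delta^\infty$ at infinity, with its usual compact, totally disconnected topology. Given $\omega\in\Omega$, choose an element of $\G$ that maps the dominant cone to a sector representing $\omega$. Let $\G_\omega$ be the set of $a\in\G$ that agree with this element on a translate of the dominant cone.

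Every chamber $c$ is of the form $a(u)$ with $a\in\G_\omega$, and $u=\rho_\omega(c)$ does not depend on $a$. The map $\rho_\omega:\Ch\to W$ is the retraction centered at $\omega$. It has the following property.
\begin{enumerate}
\item[(B5)] A panel of type $s$ is mapped onto a pair $\{u,us\}$. Exactly one of its chambers is mapped to the alcove on the positive side of the wall between $u$ and $us$.
\end{enumerate}
A different choice changes $\rho_\omega$ by a translation. Thus $\bar\rho_\omega(c)\in W_0$ and $\rho_\omega(c)^{-1}\rho_\omega(d)\in W$ are canonical. They are $\Gamma$-invariant and locally constant in $\omega$ (see \cite[Chapter 11]{AB} and \cite{Pa}). We call $(c,d)$ \emph{aligned} at $\omega$ if $\delta(c,d)=\rho_\omega(c)^{-1}\rho_\omega(d)$.

\subsection{Outline of the main results}
Let $V$ be a positive irreducible module outside the discrete series. Theorem \ref{thm:CS} states that $\pi_V$ is irreducible and that it determines $V$. Main Theorem \ref{thm:main} states that (\ref{eq:frob}) is bijective when $\sigma$ is tempered.

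Both results rest on Proposition \ref{prop:split}, which describes $L(\K(\eta))$ for a radial function $\eta$. In the first case a radial function is given, namely $F_v$. In the second case we have to construct one, and this is done in Propositions \ref{prop:horo} and \ref{prop:extreme}.

\section{Decay of correlations}\label{sec:mix}
\subsection{The invariant mean}
Let $D\subset D'$ be nonempty finite convex subsets of $W$. We can pass from $D$ to $D'$ by repeatedly adding an adjacent alcove and taking the convex hull. At each step, exactly one new wall separates two alcoves of the set. By (B3) and (B4), the number of extensions to $D'$ of an isometry on $D$ is therefore the product of the labels of the walls that cut $D'$ but not $D$.

Let $\mathcal F$ be the space of $\Gamma$-invariant functions on $\G$ that depend only on the restriction to some finite convex set $D$. For $f\in\mathcal F$ and $u\in D$, average $f$ over the isometries on $D$ with $a(u)=c$, and integrate the result against $m$. By the count above and (\ref{eq:mass}), the outcome $\int f$ depends neither on $D$ nor on $u$.

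It follows that $(f,f')=\int f\overline{f'}$ is a positive definite inner product on $\mathcal F$. It is invariant for the action of $W$ defined by
\[
(gf)(a)=f\bigl(u\mapsto a(gu)\bigr).
\]

\begin{lem}\label{lem:eigen}
Let $0\ne\lambda\in X$. An eigenfunction $f\in\mathcal F$ of $t_\lambda$ is constant.
\end{lem}
\begin{proof}
If $f$ depends only on $D$, then it also depends only on $t_{n\lambda}D$, for every $n\in\Z$. Hence $f$ is invariant under $\alpha$-moves whenever $\alpha(\lambda)\ne0$. By Corollary \ref{cor:all} it is invariant under all moves.

Suppose that $f$ depends only on $D'$, and that $D'$ arises from a convex set $D''$ by one step as above, adding the alcove $us$. Let $a$ and $a'$ agree on $D''$. By (B4), a move across the wall between $u$ and $us$ changes $a$ into an element that agrees with $a'$ on $D'$. So $f$ depends only on $D''$.

Repeating this, we see that $f$ is a function of $a(u)$ alone, for any chosen $u\in W$. In particular $f(a)=f_1(a(1))=f_s(a(s))$ for $s\in S$. Thus $f_1(c)=f_s(d)$ whenever $\delta(c,d)=s$. A panel has at least three chambers, so $f_1$ is constant on panels, and hence constant.
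\end{proof}

\begin{thm}\label{thm:mix}
Let $f,f'\in\mathcal F$, and suppose that one of them has mean zero. There is an $\epsilon>0$ such that $(gf,f')=O(e^{-\epsilon l(g)})$ for $g\in W$.
\end{thm}
\begin{proof}
We may assume that both have mean zero. Since $W$ is the union of the sets $W_0t_\lambda W_0$ with $\lambda\in X^+$, it suffices to consider $g=t_\lambda$ with $\lambda\in X^+$.

The convex hulls of the pairs $\{t_{-\nu},t_\nu\}$, $\nu\in X^+$, exhaust $W$. So $f$ and $f'$ lie, for some $\nu$, in the finite dimensional space $\mathcal F_\nu$ of functions of mean zero that depend only on $a(t_{-\nu})$ and $a(t_\nu)$. Let $\Pi_\lambda$ be the compression of $t_\lambda$ to $\mathcal F_\nu$. We claim that
\begin{equation}\label{eq:semi}
\Pi_{\lambda+\mu}=\Pi_\lambda\Pi_\mu\qquad(\lambda,\mu\in X^+).
\end{equation}

Let $f_1,f_2\in\mathcal F_\nu$. By (B1), $t_\mu f_1$ depends only on $a(t_{-\nu})$ and $a(t_{\nu+\mu})$, while $t_{-\lambda}f_2$ depends only on $a(t_{-\nu-\lambda})$ and $a(t_\nu)$. When $a(t_{\pm\nu})$ are given, the chambers $a(t_{\nu+\mu})$ and $a(t_{-\nu-\lambda})$ are independent and uniformly distributed, again by (B1). Therefore
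\[
(t_\mu f_1,t_{-\lambda}f_2)=(\Pi_\mu f_1,\Pi_\lambda^*f_2),
\]
which is (\ref{eq:semi}).

Let $\lambda\ne0$. An eigenvector of the contraction $\Pi_\lambda$ with eigenvalue of modulus $1$ is an eigenvector of the isometry $t_\lambda$. By Lemma \ref{lem:eigen} there is none, so $\Pi_\lambda$ has spectral radius less than $1$. The monoid $X^+$ is finitely generated, and the result follows from (\ref{eq:semi}).
\end{proof}

\subsection{Application to the bimodule $\Nc$}
\begin{lem}\label{lem:prefix}
For each $R$ there is a finite set $Y\subset W$ with the following property. Every $w\in W$ can be written as $w=gy$ with $y\in Y$, in such a way that $l(gyv)=l(g)+l(yv)$ whenever $l(v)\le R$.
\end{lem}
\begin{proof}
Let $I(u)$ be the set of walls separating $1$ and $u$. It is determined by the number of its walls, in each parallel class, on either side of the fundamental alcove. By Dickson's lemma, every subset of $W$ therefore has finitely many elements that are minimal for inclusion of the sets $I(u)$.

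Let $J$ be the union of the $I(v)$ with $l(v)\le R$. Partition $W$ according to $I(u)\cap J$, and let $Y$ consist of the inverses of the minimal elements of the finitely many parts.

Given $w$, choose $u=y^{-1}$ minimal in the part of $w^{-1}$, with $I(u)\subset I(w^{-1})$. The walls between $u$ and $w^{-1}$ belong neither to $I(u)$ nor to $J$. So none of them separates $u$ from an element $v$ with $l(v)\le R$. This says that $l(wv)=l(wu)+l(u^{-1}v)$, and we take $g=wu$.
\end{proof}

\begin{prop}\label{prop:bimod}
Let $x,x'\in\M$, and suppose that one of them lies in $\Nc$. There are $C,\epsilon>0$ such that, for all $w,w'\in W$,
\[
|(N_wx,x'N_{w'})|\le Ce^{-\epsilon l(w)}.
\]
\end{prop}
\begin{proof}
For $z\in\M$ and $v\in W$ define $f_{z,v}\in\mathcal F$ by
\[
f_{z,v}(a)=q(v)^{1/2}z(a(1),a(v)).
\]
Then $(z,z')=\sum_v(f_{z,v},f_{z',v})$. Moreover, $z\in\Nc$ if and only if all $f_{z,v}$ have mean zero.

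Let $R$ bound the ranges of $x$ and $x'$. Apply Lemma \ref{lem:prefix} to $w$ and to $w'^{-1}$, and write $w=gy$ and $w'=y'g'$. Put $z=N_yx$ and $z'=x'N_{y'}$. These elements range over a finite set, one of them lies in $\Nc$, and
\[
N_wx=N_gz,\qquad x'N_{w'}=z'N_{g'}.
\]

By (B2), $l(gv)=l(g)+l(v)$ if $f_{z,v}\ne0$, and $l(v'g')=l(v')+l(g')$ if $f_{z',v'}\neq0$. Hence (B1) gives $f_{N_gz,gv}=gf_{z,v}$ and $f_{z'N_{g'},v'g'}=f_{z',v'}$ for all $v,v'$. We conclude that
\[
(N_wx,x'N_{w'})=\sum_{gv=v'g'}(gf_{z,v},f_{z',v'}).
\]
Only finitely many pairs of functions occur here, and $l(w)-l(g)$ is bounded. Now apply Theorem \ref{thm:mix}.
\end{proof}

\section{Irreducibility}\label{sec:irr}
\begin{prop}\label{prop:split}
Let $\sigma$ be any unitary representation of $\Gamma$, and let $\eta\in L(\sigma)$ be radial. Then
\begin{equation}\label{eq:split}
L(\K(\eta))=\overline{\He\eta}\oplus\overline{\Nc\eta}.
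\end{equation}
An irreducible submodule $V'$ of $\overline{\Nc\eta}$ either belongs to the discrete series, or satisfies $r(V')<r(\overline{\He\eta})$.
\end{prop}
\begin{proof}
The two summands are orthogonal because $\eta$ is radial. Suppose that $F\in L(\K(\eta))$ is orthogonal to $\M\eta$. Testing against the characteristic functions of the $\Gamma$-orbits in $\Ch\times\Ch$, we find that $F(c)\perp\eta(d)$ for all $c,d$. So $F=0$, and (\ref{eq:split}) follows.

Put $r=r(\overline{\He\eta})$. There is an $x\in\Nc$ such that $V'$ is not orthogonal to $\xi=x\eta$. Then $V'$ is isomorphic to a submodule of $\overline{\He\xi}$. Since $\eta$ is radial,
\[
(N_w\xi,\xi)=(E(x^*N_wx)\eta,\eta)=\sum_{w'}(N_wx,xN_{w'})\,(N_{w'}\eta,\eta).
\]
If $x$ has range at most $R$, only the $w'$ with $l(w')\le l(w)+2R$ contribute. Their number is polynomial in $l(w)$. Proposition \ref{prop:bimod} now shows that $(N_w\xi,\xi)=O(e^{\beta l(w)})$ for some $\beta<r$. Apply Lemma \ref{lem:growth}.
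\end{proof}

\begin{thm}\label{thm:CS}
Let $V$ and $V'$ be positive irreducible modules.
\begin{enumerate}
\item[(i)] The representation $\pi_V$ of $\Gamma$ is irreducible if and only if $V$ does not belong to the discrete series.
\item[(ii)] If neither module belongs to the discrete series, then $\pi_V\simeq\pi_{V'}$ if and only if $V\simeq V'$.
\end{enumerate}
\end{thm}
\begin{proof}
Suppose that neither module belongs to the discrete series. By symmetry we may assume that $r(V')\ge r(V)$. Apply Proposition \ref{prop:split} to $\eta=F_v$, with $0\ne v\in V$. The first summand of (\ref{eq:split}) is $V$, and $V'$ does not occur in the second. By (\ref{eq:frob}),
\[
\dim\Hom_\Gamma(\pi_{V'},\pi_V)\le\dim\Hom_\He(V',V).
\]
This proves (ii). Taking $V'=V$, it also proves the irreducibility of $\pi_V$.

If $V$ belongs to the discrete series, then $\pi_V$ is contained in a multiple of the regular representation of $\Gamma$, by Lemma \ref{lem:pos}. The regular representation of an infinite discrete group has no irreducible subrepresentations.
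\end{proof}

\section{Localization over the chambers at infinity}\label{sec:loc}
\subsection{Covariant representations}
We call $(\sigma,\K)$ \emph{covariant} if $\K$ also carries a unital $*$-representation of $C(\Omega)$ that is compatible with the action of $\Gamma$.

\begin{lem}\label{lem:cov}
Every tempered representation of $\Gamma$ is contained in a tempered covariant representation.
\end{lem}
\begin{proof}
A representation of $C^*_r(\Gamma)\subset B(\ell^2(\Gamma))$ is contained in the restriction of a unital representation of $B(\ell^2(\Gamma))$, by \cite[Proposition 2.10.2]{Di}. Any orbit map $\Gamma\to\Omega$ gives an equivariant homomorphism $C(\Omega)\to\ell^\infty(\Gamma)\subset B(\ell^2(\Gamma))$.
\end{proof}

Let $(\sigma,\K)$ be covariant. The \emph{germ} $\xi_\omega$ of $\xi\in\K$ at $\omega$ is its class modulo the vectors annihilated by the characteristic function of some compact open neighborhood of $\omega$. Since $\Omega$ is compact, a vector is zero if all its germs are zero.

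Consider $\Gamma$-invariant kernels $k(c,d,\omega)$ that have finite range, uniformly in $\omega$, and are locally constant in $\omega$. They form a $*$-algebra containing $\M$. By (\ref{eq:mass}) it has a $*$-representation on $L(\sigma)$, given by
\[
(kF)(c)=\sum_dk(c,d,\cdot)F(d).
\]
On germs this reads $(kF)(c)_\omega=\sum_dk(c,d,\omega)F(d)_\omega$. For kernels of range at most $R$ we have
\begin{equation}\label{eq:schur}
\Vert k\Vert\le C_R\sup|k|.
\end{equation}

\subsection{Horospherical functions}
Fix $\omega$ and $\varpi\in X^+$. A minimal gallery from $u$ to $t_\varpi u$ crosses all its walls towards the positive side. By (B5), each chamber $c$ is therefore aligned with a unique chamber $p_\varpi(c)$ such that $\rho_\omega(p_\varpi(c))=t_\varpi\rho_\omega(c)$. For the same reason,
\begin{equation}\label{eq:fibre}
p_\varpi^{-1}(b)=\{c\mid\delta(c,b)=w_b\},\qquad w_b=\rho_\omega(b)^{-1}t_\varpi\rho_\omega(b).
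\end{equation}
Observe that $w_b$ is the translation by a $W_0$-conjugate of $\varpi$.

\begin{dfn}
A function $\eta\in L(\sigma)$ is called horospherical if there is a nonzero $\varpi\in X^+$ with the following property. For all $\omega$ and all $n\geq1$, the function $c\mapsto\eta(c)_\omega$ is constant on the fibers of the map $p_{n\varpi}$ attached to $\omega$.
\end{dfn}

\begin{prop}\label{prop:horo}
A horospherical function is radial.
\end{prop}
\begin{proof}
Let $S_n(c,b,\omega)$ be equal to $q(t_{n\varpi})^{-1/2}$ if $b=p_{n\varpi}(c)$, and to $0$ otherwise. By (\ref{eq:fibre}) we have $S_n^*S_n=1$, and $S_nS_n^*$ averages over the fibers of $p_{n\varpi}$. So $\eta=S_nS_n^*\eta$. For $x\in\Nc$ it follows that
\[
|(x\eta,\eta)|\le\Vert S_n^*xS_n\Vert\,\Vert\eta\Vert^2 .
\]
We show that the right hand side tends to $0$.

The barycenters of the chambers $p_{n\varpi}(c)$ move with constant speed along a geodesic ray. The endpoint of this ray at infinity depends only on $\omega$ and $\varpi$. In a CAT(0) space the distance between asymptotic rays does not increase. Hence the kernels $S_n^*xS_n$ have range at most some $R$ that is independent of $n$.

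By (\ref{eq:fibre}), applied to $n\varpi$, we have
\[
(S_n^*xS_n)(b,b',\omega)=(N_{w_b}^*xN_{w_{b'}})(b,b').
\]
Let $y\in\M$ be the characteristic function of the $\Gamma$-orbit of $(b,b')$. Then this entry equals $(xN_{w_{b'}},N_{w_b}y)/(y,y)$. There are only finitely many such $y$ of range at most $R$, and $l(w_b)=nl(t_\varpi)$. So the entries tend to $0$ uniformly, by Proposition \ref{prop:bimod}. Now use (\ref{eq:schur}).
\end{proof}

\subsection{Eigenvectors of $\theta_\lambda$}
Let $\varrho$ be the sum of the positive roots.

\begin{lem}\label{lem:tri}
Suppose that $\delta(c,d)=t_\lambda$. If $(c,d)$ is aligned at $\omega$, then $\bar\rho_\omega(d)=\bar\rho_\omega(c)$. Otherwise $\varrho(\bar\rho_\omega(d)\lambda)<\varrho(\bar\rho_\omega(c)\lambda)$.
\end{lem}
\begin{proof}
The first assertion is clear. Let $c=c_0,\dots,c_n=d$ be a minimal gallery. Put $g_j=\delta(c,c_j)$ and $u_j=\rho_\omega(c_j)g_j^{-1}$. Then $u_0=\rho_\omega(c)$ and $u_n=\rho_\omega(d)t_{-\lambda}$.

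Suppose that $u_j\ne u_{j-1}$. By (B5), $u_j$ is then the reflection of $u_{j-1}$ in the wall $\{\alpha=k\}$, $\alpha\in\Phi^+$, between $u_{j-1}g_{j-1}$ and $u_{j-1}g_j$, and the second of these alcoves is on the positive side. They are consecutive alcoves of a minimal gallery from $u_{j-1}$ to its translate by $\bar u_{j-1}\lambda$. Hence $\alpha(\bar u_{j-1}\lambda)>0$, and so $\varrho(\bar u_j\lambda)<\varrho(\bar u_{j-1}\lambda)$. If $(c,d)$ is not aligned, this happens at least once.
\end{proof}

\begin{prop}\label{prop:extreme}
Let $\sigma$ be covariant and $0\ne\lambda\in X^+$. Suppose that $0\ne F\in L(\sigma)$ satisfies $\theta_\lambda F=\zeta F$ with $|\zeta|=1$. Then there is a horospherical $\eta\in L(\sigma)$ with $(F,\eta)\ne0$.
\end{prop}
\begin{proof}
For $u\in W_0$ let $1_u$ be the diagonal kernel given by the characteristic function of $\{\bar\rho_\omega(c)=u\}$. The $1_u$ are orthogonal projections with sum $1$. Among the $u$ with $1_uF\ne0$, choose one for which $\varrho(u\lambda)$ is minimal. Put $\eta=1_uF$ and $\mu=u\lambda$. Then $(F,\eta)=\Vert\eta\Vert^2\neq0$.

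We first determine the behavior of $\eta$ in the direction $\mu$. Let $A(c,d,\omega)$ be the characteristic function of the set where $\delta(c,d)=t_\lambda$, $\bar\rho_\omega(c)=u$, and $(c,d)$ is aligned. By Lemma \ref{lem:tri} and the choice of $u$,
\begin{equation}\label{eq:diag}
\zeta\eta=1_u\theta_\lambda F=q(t_\lambda)^{-1/2}A\eta .
\end{equation}

Consider the walls crossed in going from $u$ to $t_\mu u$. Let $q_+$ and $q_-$ be the products of the labels of those crossed towards the positive and the negative side, respectively. Then $q_+q_-=q(t_\lambda)$. By (B5), each nonzero row of $A(\cdot,\cdot,\omega)$ has sum $q_-$, and each nonzero column has sum $q_+$. Using (\ref{eq:mass}) and (\ref{eq:diag}) we obtain
\begin{multline*}
\sum_{c\in\Gamma\backslash\Ch}m(c)\sum_d\bigl\Vert A(c,d,\cdot)\bigl(q_+^{-1/2}\eta(d)-\zeta q_-^{-1/2}\eta(c)\bigr)\bigr\Vert^2\\
=2\Vert\eta\Vert^2-2\operatorname{Re}\bigl(\bar\zeta\,q(t_\lambda)^{-1/2}(A\eta,\eta)\bigr)=0 .
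\end{multline*}
So every term vanishes. With $z=\zeta(q_+/q_-)^{1/2}$ this gives
\begin{equation}\label{eq:flow}
\eta(a(t_\mu g))_\omega=z\,\eta(a(g))_\omega\qquad(\omega\in\Omega,\ a\in\G_\omega,\ g\in W).
\end{equation}
Here both sides are zero if $\bar g\ne u$.

Fix $\omega$. Let $f$ be the function on $\G_\omega$ that assigns to $a$ the family $(\eta(a(g))_\omega)_{g\in W}$. If $\alpha(\mu)\neq0$, every orbit of $t_\mu$ meets every half-space $\{\alpha>k\}$. By (\ref{eq:flow}), $f$ is therefore invariant under $\alpha$-moves for all such $\alpha\in\Phi^+$.

Choose a simple root $\alpha_0$ with $\alpha_0(\mu)\ne0$, and a nonzero $\varpi\in X^+$ on which all other simple roots vanish. By Proposition \ref{prop:mautner}, $f$ is invariant under $\alpha$-moves whenever $\alpha(\varpi)>0$.

Finally, suppose that $p_{n\varpi}(c)=p_{n\varpi}(c')=b$, and put $g=\rho_\omega(c)$. Take a minimal gallery $b=c'_0,\dots,c'_k=c'$. Its image $t_{n\varpi}g=g_0,\dots,g_k=g$ crosses only walls of roots with $\alpha(\varpi)>0$, each from the positive side. Choose $a\in\G_\omega$ with $a(g)=c$, so that $a(g_0)=b$. If $a(g_j)=c'_j$, then by (B4) a move fixing the positive side of the wall between $g_j$ and $g_{j+1}$ achieves $a(g_{j+1})=c'_{j+1}$. This does not change $f(a)$. After $k$ steps we find $\eta(c)_\omega=\eta(c')_\omega$.
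\end{proof}

\subsection{The characterization of $\pi_V$}
Denote by $L(\sigma)^\flat$ the closed span of the irreducible submodules of $L(\sigma)$ that do not belong to the discrete series.

\begin{thm}[Main Theorem]\label{thm:main}
Let $(\sigma,\K)$ be a tempered representation of $\Gamma$.
\begin{enumerate}
\item[(i)] Formula (\ref{eq:gram}) holds for all $F,F'\in L(\sigma)^\flat$ and all $c,c'\in\Ch$.
\item[(ii)] Let $V$ be a tempered irreducible module outside the discrete series. Then (\ref{eq:frob}) is an isomorphism
\[
\Hom_\Gamma(\pi_V,\sigma)\simeq\Hom_\He(V,L(\sigma)).
\]
\item[(iii)] For such $V$, the representation $\pi_V$ is the only irreducible tempered representation $\sigma$ of $\Gamma$, up to equivalence, for which $V$ occurs in $L(\sigma)$.
\end{enumerate}
\end{thm}
\begin{proof}
(i). Let $\eta$ be a radial function with values in a tempered representation. By (\ref{eq:temp}) and Proposition \ref{prop:split},
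\begin{equation}\label{eq:flat}
L(\K(\eta))^\flat\subset\overline{\He\eta}.
\end{equation}
Choose a maximal family of nonzero radial functions $\eta_j\in L(\sigma)$ such that the spaces $\K(\eta_j)$ are mutually orthogonal. Let $\K'$ be the orthogonal complement of their sum. We claim that $L(\K')^\flat=0$.

Suppose that $L(\K')$ contains an irreducible submodule outside the discrete series. It is tempered by (\ref{eq:temp}). By Theorem \ref{thm:op}(i) it contains an eigenvector $F$ of some $\theta_\lambda$, $\lambda\neq0$, with eigenvalue of modulus $1$. Embed $\K'$ in a tempered covariant representation $\tilde\K$, using Lemma \ref{lem:cov}. Propositions \ref{prop:extreme} and \ref{prop:horo} give a radial $\eta\in L(\tilde\K)$ with $(F,\eta)\ne0$.

Let $P$ be the orthogonal projection of $\tilde\K$ onto $\K(\eta)$. Then $P\circ F$ is a nonzero element of $L(\K(\eta))^\flat$, and it is radial by (\ref{eq:flat}). The polar decomposition of $P|_{\K'}$ gives a $\Gamma$-equivariant isometry from $\overline{P\K'}$ into $\K'$. This isometry carries $P\circ F$ to a nonzero radial element of $L(\K')$, contrary to maximality. The claim is proved.

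By the claim and (\ref{eq:flat}), any $F,F'\in L(\sigma)^\flat$ are sums of components $F_j,F'_j\in\overline{\He\eta_j}$. Formula (\ref{eq:gram}) holds for each pair $F_j,F_j'$, and both of its sides are additive over $j$.

(ii). By Schur's lemma, an element $\iota\in\Hom_\He(V,L(\sigma))$ is a multiple of an isometry. Compare (\ref{eq:gram}) with (\ref{eq:form}). We see that $e_c\otimes v\mapsto\iota(v)(c)$ is a multiple of an isometry as well. It extends to an element of $\Hom_\Gamma(\pi_V,\sigma)$ whose image under (\ref{eq:frob}) is $\iota$.

(iii). Combine (ii) with Lemma \ref{lem:pos} and Theorem \ref{thm:CS}.
\end{proof}

\section{Applications and closing remarks}
\subsection{The boundary representations}
Fix a chamber $o$, and normalize the retractions by $\rho_\omega(o)\in W_0$. Write $\rho_\omega(c)=t_{h_\omega(c)}\bar\rho_\omega(c)$. Let $Q$ be the character of $X$ with $Q(\lambda)=q(t_\lambda)$ for $\lambda\in X^+$.

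Let $\nu$ be the harmonic measure on $\Omega$ based at the special vertex of $o$ that corresponds to the origin. It satisfies $d(\gamma\nu)/d\nu(\omega)=Q(h_\omega(\gamma o))$, see \cite{Pa}. Each unitary character $\chi$ of $X$ thus defines a unitary representation $\kappa_\chi$ of $\Gamma$ on $L^2(\Omega,\nu)$:
\[
(\kappa_\chi(\gamma)f)(\omega)=(Q^{1/2}\chi)(h_\omega(\gamma o))\,f(\gamma^{-1}\omega).
\]

Let $I_\chi$ be the principal series module of $\He$ in the model of \cite{Ma}. It consists of the functions $\phi$ on $W$ with $\phi(t_\mu u)=(Q^{1/2}\chi)(\mu)\phi(u)$. The action is
\[
(T_s\phi)(u)=
\begin{cases}
\phi(us)+(q_s-1)\phi(u)&\text{if $us$ is on the positive side,}\\
q_s\phi(us)&\text{otherwise,}
\end{cases}
\]
where the side refers to the wall between $u$ and $us$. The eigenvalues of $\theta_\lambda$ on $I_\chi$ are the numbers $\chi(u\lambda)$, $u\in W_0$.

\begin{cor}\label{cor:bdry}
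The representation $\kappa_\chi$ is the direct sum of the irreducible representations $\pi_V$, where $V$ runs over the constituents of $I_\chi$. In particular, the quasi-regular representation $\kappa_1$ of $\Gamma$ on $L^2(\Omega,\nu)$ is irreducible.
\end{cor}
\begin{proof}
The action of $\Gamma$ on $\Omega$ is amenable \cite{Le}, so $\kappa_\chi$ is tempered. By (B5), the formula $F_\phi(c)(\omega)=\phi(\rho_\omega(c))$ embeds $I_\chi$ in $L(\kappa_\chi)$. The image is an orthogonal sum of irreducible modules. By Theorem \ref{thm:op}(i), none of them belongs to the discrete series. According to (\ref{eq:gram}), the values of these summands span mutually orthogonal copies of the corresponding $\pi_V$.

It remains to see that the values are total. Let $\phi\ne0$ be supported on the translations, and let $\delta(o,c)\in W_0t_\lambda$ with $\lambda\in X^+$. By (B5), $h_\omega(c)=\lambda$ on the set $\{\omega\mid\bar\rho_\omega(c)=1\}$. So $F_\phi(c)$ is a nonzero multiple of the characteristic function of that set. These are the cylinder sets of $\Omega$, and their characteristic functions span the locally constant functions.

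The module $I_1$ is irreducible when all $q_s>1$, by Kato's criterion \cite{Ka}. This gives the last assertion.
\end{proof}

\subsection{Lattices in $p$-adic groups}
Let $G$ be the group of rational points of a simply connected, isotropic, almost simple group over a non-archimedean local field. Let $I$ be an Iwahori subgroup and $\Gamma$ a cocompact lattice. Then $\Ch=G/I$, and $L(\sigma)$ is the space of $I$-fixed vectors of $\operatorname{Ind}_\Gamma^G\sigma$. If $\pi$ is an irreducible unitary representation of $G$ with $V=\pi^I\neq0$, then $\pi_V=\pi|_\Gamma$.

In this situation Theorem \ref{thm:CS} is the Iwahori-spherical case of the theorem of Cowling and Steger. The Main Theorem gives a reciprocity law.

\begin{cor}
Let $\pi$ be an irreducible tempered representation of $G$ with $\pi^I\ne0$ that is not square integrable. For every tempered representation $\sigma$ of $\Gamma$,
\[
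\Hom_G(\pi,\operatorname{Ind}_\Gamma^G\sigma)\simeq\Hom_\Gamma(\pi|_\Gamma,\sigma).
\]
\end{cor}
\begin{proof}
An isometric $\He$-homomorphism from $\pi^I$ to the $I$-fixed vectors of a unitary representation preserves the matrix coefficients of $G$. It therefore extends uniquely to $\pi$. So the left hand side equals $\Hom_\He(V,L(\sigma))$, and Theorem \ref{thm:main}(ii) applies.
\end{proof}

\subsection{A remark on the hypotheses}
The temperedness of $\sigma$ cannot be omitted. For trivial $\sigma$ the left hand side above is a space of automorphic forms, while the right hand side is zero.

The assumption that $\Gamma$ preserves types is harmless for questions of irreducibility, since it always holds on a subgroup of finite index. Cocompactness is used in Theorem \ref{thm:mix} and in Proposition \ref{prop:horo}. We make no claim about non-uniform lattices, nor about the conjecture of \cite{BM} for other measure classes on $\Omega$.

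\section{Appendix: Moves of apartments}\label{app}
\subsection{Generalized polygons}
We view a thick generalized $m$-gon as a bipartite graph. Recall that a path without backtracking of length at most $m+1$ lies on a $2m$-cycle, and that this cycle is unique if the length is $m+1$.

Fix an edge $\{x_0,x_1\}$, and consider the labeled cycles $(x_i)_{i\in\Z/2m}$ through it. For $0\le i\le m-1$, two such cycles are \emph{$i$-related} if they agree at $x_{-i},\dots,x_{m-i}$.

\begin{lem}\label{lem:polygon}
Let $0<j<m-1$. Any two labeled cycles through $\{x_0,x_1\}$ are joined by a chain of $i$-relations with $i\ne j$.
\end{lem}
\begin{proof}
The relabeling $k\mapsto1-k$ replaces $j$ by $m-1-j$. So we may assume that $r=m-j$ satisfies $2r\le m+1$. Call $(x_1,\dots,x_{r+1})$ the \emph{arm} of a cycle.

Suppose first that $x$ and $x'$ have the same arm. For $i=0,\dots,j-1$ in turn, use an $i$-relation to replace $x_{-i-1}$ by $x'_{-i-1}$. This changes neither the arm nor the vertices already adjusted. The resulting cycle agrees with $x'$ on the path $x_{-j},\dots,x_{r+1}$ of length $m+1$. Hence it equals $x'$.

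Suppose next that $x_2\ne x_2'$. The two arms together form a path of length $2r\le m+1$, which lies on a $2m$-cycle. Let $y$ be the vertex of this cycle opposite to $x_1$. There is a path of length $m$ from $x_1$ to $y$ through $x_0$. Joining it to either half of the cycle, we obtain two $(m-1)$-related cycles whose arms are those of $x$ and $x'$. Now apply the first case.

If $x_2=x_2'$, we pass through a cycle with a different vertex $x_2$. Such a cycle exists by thickness.
\end{proof}

\subsection{Generation of moves}
\begin{lem}\label{lem:root}
Let $\mu\in\mathfrak{t}$, and let $\alpha_0$ be a simple root with $\alpha_0(\mu)\neq0$. If $\alpha\in\Phi^+$ involves $\alpha_0$ and $\alpha(\mu)=0$, then $\alpha$ is a sum of two positive roots that do not vanish on $\mu$.
\end{lem}
\begin{proof}
We use induction on the height. The root $\alpha$ is not simple, so $\alpha=\beta+\gamma$ with $\beta,\gamma\in\Phi^+$, where $\beta$ involves $\alpha_0$. If $\beta(\mu)\ne0$ we are done.

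Otherwise $\gamma(\mu)=0$, and by induction $\beta=\beta_1+\beta_2$ with $\beta_i(\mu)\ne0$. In the complex Lie algebra of $\Phi$ we have $[[e_{\beta_1},e_{\beta_2}],e_\gamma]\ne0$. By the Jacobi identity one of the $\beta_i+\gamma$ is a root, say $\beta_2+\gamma$. Then $\alpha=\beta_1+(\beta_2+\gamma)$ is the required decomposition.
\end{proof}

\begin{prop}\label{prop:mautner}
Let $\mu\in\mathfrak{t}$, and let $f$ be a map from $\G_\omega$ to any set. Suppose that $f$ is invariant under $\alpha$-moves for all $\alpha\in\Phi^+$ with $\alpha(\mu)\neq0$. Let $\alpha_0$ be a simple root with $\alpha_0(\mu)\ne0$. Then $f$ is invariant under $\alpha$-moves for all $\alpha\in\Phi^+$ that involve $\alpha_0$.
\end{prop}
\begin{proof}
We may assume that $\alpha(\mu)=0$. Let $\Psi$ be the set of roots in the plane spanned by the two roots of Lemma \ref{lem:root}, and put $\Psi^+=\Psi\cap\Phi^+$. Then $\alpha$ is not simple in $\Psi^+$, and it is the only root of $\Psi^+$ that vanishes on $\mu$. It suffices to write every $\alpha$-move as a succession of $\beta$-moves with $\beta\in\Psi^+\setminus\{\alpha\}$.

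Each apartment of $\Delta^\infty$ bounds a unique apartment of $\Delta$. So we may identify $\G_\omega$ with the set of marked apartments of $\Delta^\infty$ that send the dominant Weyl chamber to $\omega$. For $\beta\in\Phi^+$, two of them differ by a $\beta$-move if and only if they agree on the half-apartment $\{\beta>0\}$ at infinity. To see the ``if'' part, take a point common to the two apartments of $\Delta$. The rays from this point to the shared half-apartment fill a common half-space. The building $\Delta^\infty$ is thick, by (B4).

Let $a$ and $a'$ differ by an $\alpha$-move. Choose a face $Z$ of the Coxeter complex of $W_0$ that spans the common kernel of $\Psi$. The residue of $a(Z)=a'(Z)$ in $\Delta^\infty$ is a thick generalized $m$-gon, with $m=|\Psi^+|$. In it, $a$ and $a'$ trace out labeled cycles through a common edge, namely the image of the Weyl chamber at $Z$ on which $\Psi^+$ is positive.

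The roots of $\Psi^+$ correspond to the $i$-relations, and the two simple ones to $i=0$ and $i=m-1$. By Lemma \ref{lem:polygon}, the two cycles are joined by a chain of relations belonging to roots $\beta\in\Psi^+\setminus\{\alpha\}$. Each step lifts to a $\beta$-move, since a half-apartment of $\Delta^\infty$ and a chamber adjacent to it across its wall lie in an apartment. Starting from $a$, we arrive at some $a''\in\G_\omega$ that agrees with $a'$ on all Weyl chambers at $Z$.

Moreover, both $a''$ and $a'$ agree with $a$ on all Weyl chambers on which $\Psi^+$ is positive. Let $C$ be the Weyl chamber at $Z$ on which $\Psi^+$ is negative. Then $a''$ and $a'$ agree on the opposite chambers $C$ and $-C$. Hence $a''=a'$.
\end{proof}

\begin{cor}\label{cor:all}
Let $0\ne\mu\in\mathfrak t$. A function on $\G$ that is invariant under $\alpha$-moves for all $\alpha\in\Phi$ with $\alpha(\mu)\ne0$ is invariant under all moves.
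\end{cor}
\begin{proof}
Let $a$ and $a'$ differ by an $\alpha$-move. After changing all markings, and $\mu$, by an element of $W_0$, we may assume that $\alpha$ is dominant. Since $\Phi$ is irreducible, $\alpha$ then involves every simple root. Both $a$ and $a'$ lie in the set $\G_\omega$ defined by $a$, and Proposition \ref{prop:mautner} applies.
\end{proof}

\end{document}
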